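\documentclass[reqno,oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
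\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h^*}
\newcommand{\hreg}{\mathfrak h^*_{\mathrm{reg}}}
\newcommand{\Treg}{\overline{\mathbb T}_{\mathrm{reg}}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\len}{len}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[Stability conditions on Slodowy varieties]
{Stability conditions on Slodowy varieties and the affine braid group}
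\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stability conditions; Springer resolution; affine braid group;
exotic t-structures}

\begin{abstract}
Let $X$ be the Springer resolution of a Slodowy slice in a complex semisimple
Lie algebra, and let $\cD$ be the derived category of sheaves supported on its
central fibre. We prove that the central charges
$F\mapsto\chi(F\otimes\cO(\lambda))$, for complex $\lambda$ off the affine root
hyperplanes, lift to a holomorphic, braid-equivariant map from the universal
cover of the hyperplane complement to $\Stab(\cD)$. Its real points are the
exotic t-structures of Bezrukavnikov--Mirkovi\'c. This extends Bridgeland's
covering for Kleinian singularities to all nilpotent orbits in all types, that
is, to every two-sided cell of an affine Weyl group. The proof passes through
characteristic $p$, where large-volume stability conditions on the flag variety
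induce stability conditions on $D$-modules and the volume is divided by $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{From the subregular cell to all cells}

Stability conditions on the 2-Calabi--Yau category of a Coxeter graph give a
covering of a complexified hyperplane complement. For simply-laced finite and
affine graphs this is due to Thomas and Bridgeland \cite{Tho06,Bri09}. Heng and
Licata \cite{HL24} treat arbitrary graphs, using the fusion-equivariant
stability conditions of Dell, Heng and Licata \cite{DHL}. The introduction of
\cite{DHL} predicts that these coverings are a small part of a theory of
equivariant stability conditions on the cell quotients of the Hecke category.

The 2-Calabi--Yau categories belong to the subregular cell. There the central
charge is linear in the parameter, and the Euler form controls the support
property. Both features are lost in higher cells. In this paper we construct the
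covering for every two-sided cell of every affine Weyl group, on the geometric
module category attached to the cell.

Let $\fg$ be a complex semisimple Lie algebra with flag variety $\cB$, Weyl
group $W$ and root lattice $Q$. The two-sided cells of $\Waff=W\ltimes Q$
correspond to the nilpotent orbits of $\fg$ \cite{Lus89}. Fix a nilpotent element
$e$, let $X\subset T^*\cB$ be the preimage of a Slodowy slice at $e$, and let
$\cB_e\subset X$ be the Springer fibre. Put
\[
\cD=D^b\Coh_{\cB_e}(X),\qquad Z_\lambda(F)=\chi(F\otimes\cO(\lambda)).
\]
The number $Z_\lambda(F)$ is a polynomial in the weight $\lambda$, of degree at
most $\dim\cB_e$, so it is defined for all $\lambda\in\fh$. Set
\[
\hreg=\{\lambda\in\fh:\langle\lambda,\alpha^\vee\rangle\notin\Z
\text{ for all roots }\alpha\}.
\]
The affine braid group $\BB=\pi_1(\hreg/\Waff)$ acts on $\cD$ \cite{BR12}. Each
real alcove $A\subset\hreg$ determines an \emph{exotic} heart $\cA_A\subset\cD$
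\cite{BM13}, whose analogue in large characteristic is a category of
$\fg$-modules. We prove the following.

\begin{thmx}[= Theorem \ref{thm:main}]\label{thm:A}
For every $\fg$ and every $e$, there is a $\BB$-equivariant holomorphic map
\[
\iota\colon\widetilde{\hreg}\longrightarrow\Stab(\cD)
\]
from the universal cover of $\hreg$, which sends a point over $\lambda$ to a
stability condition with central charge $Z_\lambda$. Over real points, the hearts
are the exotic hearts and their braid translates.

If $\fg$ is simple and $e$ is not regular, then the image of $\iota$ is a complex
submanifold of $\Stab(\cD)$, and it is a covering space of $\hreg$.
\end{thmx}

The idea of joining the exotic t-structures by stability conditions goes back to
Bezrukavnikov \cite{Bez06}. The closest earlier result is that of Anno,
Bezrukavnikov and Mirkovi\'c \cite{ABM15}. They showed that the hearts $\cA_A$ and
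the polynomials $Z_\lambda$ form a \emph{real variation of stability conditions}.
They also built a family of stability conditions over a covering of a proper
subset of $\hreg$, using central charges that are not holomorphic in $\lambda$.
To our knowledge, for simple $\fg$ the holomorphic family over all of $\hreg$ was
known only when $\dim X\le2$.

\subsection{Geometric stability conditions at every volume}

Write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$ for the coordinates given by
the simple coroots, and consider the tube domain
\[
\TT=\{\lambda\in\fh:\Im\lambda_i<0\text{ for all }i\},\qquad
\Treg=\overline\TT\cap\hreg .
\]
Thus $-\Im\lambda$ is an ample class for $\lambda\in\TT$. The main step is to
construct the family on the whole of $\TT$, with no lower bound on the volume.

\begin{thmx}[= Theorem \ref{thm:tube}, Propositions \ref{prop:closed} and
\ref{prop:points}]\label{thm:B}
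There is a continuous family $\sigma_\lambda\in\Stab(\cD)$, $\lambda\in\Treg$, with
central charges $Z_\lambda$. For real $\lambda$ in an alcove $A$, the heart of
$\sigma_\lambda$ is $\cA_A$. For $\lambda\in\TT$, the skyscraper sheaves of all
points of $\cB_e$ are $\sigma_\lambda$-stable of phase $0$.
\end{thmx}

\subsection{Fusion-equivariance}

Combined with the two main theorems of \cite{DHL}, Theorem \ref{thm:A} shows that
the family respects fusion symmetries.

\begin{corx}[= Corollary \ref{cor:fusion}]
Suppose that a fusion category $\cC$ acts on $\cD$, preserves an exotic heart, and
that every $Z_\lambda$ is $\cC$-equivariant. Then $\iota$ takes values in
$\Stab_\cC(\cD)$. For a finite group $H$ centralising the $\mathfrak{sl}_2$-triple
of $e$, the map $\iota$ induces a holomorphic map
$\widetilde{\hreg}\to\Stab_{\rep(H)}(\cD^H)$.
\end{corx}

Two parts of the picture in \cite{DHL} are not addressed here. We do not decide
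when the covering is universal. We also work with the module categories $\cD$
rather than with the cell quotients themselves, and only for affine Weyl groups.

\subsection{The method and its sources}

Li \cite{Li26} constructs stability conditions on projective varieties by
descending from a product of curves to $\PP^n$ and restricting to a subvariety;
see also \cite{CF26,LLL26}. Both steps use Polishchuk's inducing theorem
\cite{Pol07}, and the restriction step requires large volume. The exotic hearts
sit at volume zero, so this method does not reach them directly.

We bridge the gap in characteristic $p$. The tangent bundle of $\cB$ is globally
generated, and its symmetric powers have Koszul resolutions involving only
finitely many vector bundles. It follows that, above a volume threshold which is
\emph{independent of $p$}, Harder--Narasimhan filtrations are compatible with flat
connections (Proposition \ref{prop:modp}). This is a derived form of the argument
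by which Mehta and Ramanathan \cite{MR83} showed that Frobenius preserves
semistability on homogeneous spaces. By the localisation theorem of
\cite{BMR08}, flat connections on $\cB$ are sheaves on the Frobenius twist of
$T^*\cB$, and this equivalence divides the volume by $p$. Letting $p\to\infty$ we
reach every point of $\TT$. The limit $p\to\infty$ was used for real $\lambda$ in
\cite{ABM15}.

To control this limit, we need stability conditions on $(\PP^1)^M$ in all
characteristics, together with their boundary values at volume zero. We construct
them in Section \ref{sec:lines}. Away from the boundary, they and their quadratic
inequalities are variants of those of Liu \cite{Liu21}.

\subsection*{Notation and Conventions}
For a stability condition $\sigma=(\cP,Z)$ and an object $E\neq0$, we write
$\phi^\pm(E)$ for the largest and smallest Harder--Narasimhan (HN) phases and
$m(E)$ for the mass. Points of $\Stab$ satisfy the support property with respect
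to the full Grothendieck group. If $\cP(\phi)=0$ for $\phi\notin\Z$, we call
$\cP(0)$ the heart. We write $\LL$ for the open lower half-plane and $d_\LL$ for
the distance defined by $|dw|/|\Im w|$. All functors are derived.

\section{Preliminaries on deforming and inducing}

\subsection{Recap: deformations}

In this subsection $\cD$ is any triangulated category such that $K_0(\cD)$ is free
of finite rank. Fix a norm on $K_0(\cD)\otimes\R$. We say that $\sigma$ has
\emph{support constant} $C$ if $\|E\|\le C|Z(E)|$ for all semistable $E$. Then
$\|E\|\le Cm(E)$ for all $E$. The topology of $\Stab(\cD)$ is given by Bridgeland's
metric $d$, the supremum over $E$ of the differences of $\phi^+(E)$, $\phi^-(E)$
and $\log m(E)$. Support constants can therefore be chosen uniformly on compact
sets.

\begin{theorem}[{\cite{Bri07}, \cite[Proposition A.5]{BMS16}}]\label{thm:deform}
The map $\Stab(\cD)\to\Hom(K_0(\cD),\C)$ is a local homeomorphism. If $\sigma$ has
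support constant $C$, then the open ball of radius $1/C$ about its central charge
lifts to a continuous section through $\sigma$.
\end{theorem}

The second statement is the cited proposition for the quadratic form
$C^2|Z|^2-\|\cdot\|^2$. We shall use two general facts about local homeomorphisms
of Hausdorff manifolds. Two lifts of a map from a connected space coincide if they
agree at one point. If every member of a continuous family of paths lifts, with
continuously varying initial point, then the lifts vary continuously.

The next two lemmas are standard; compare \cite[Section 2]{BB17}.

\begin{lemma}\label{lem:local}
Let $E$ be $\sigma$-semistable of phase $\phi$. For all $\sigma'$ close enough to
$\sigma$, the $\sigma'$-stable factors of $E$ are $\sigma$-semistable of phase
$\phi$, and their classes lie in a finite set independent of $\sigma'$. In
particular, stability of $E$ is an open condition.
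\end{lemma}

\begin{proof}
Suppose $d(\sigma,\sigma')<\varepsilon<1/2$, and let $E'$ be a $\sigma'$-stable
factor of $E$. Then $E'\in\cP(\phi-2\varepsilon,\phi+2\varepsilon)$ and
$m_\sigma(E')\le e^{2\varepsilon}m_\sigma(E)$. By the support property, the classes
of the $\sigma$-HN factors of $E'$ lie in a fixed finite set. For small
$\varepsilon$, the only phase in $(\phi-2\varepsilon,\phi+2\varepsilon)$ that these
classes can have is $\phi$. Thus the $\sigma'$-stable factors filter $E$ inside
$\cP(\phi)$. If $E$ is $\sigma$-stable, there is only one of them.
\end{proof}

\begin{lemma}\label{lem:variation}
Let $\sigma_s$ be a path whose central charges $Z_s$ are $C^1$ in $s$, let $f$ be a
continuous function, and let $F\neq0$.
\begin{enumerate}
\item If $\Im\bigl(\dot Z_s(E)/Z_s(E)\bigr)\ge\pi f(s)$ for all $s$ and all
$\sigma_s$-semistable $E$, then $\phi^\pm_s(F)-\int^sf$ is non-decreasing.
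\item If $\Re\bigl(\dot Z_s(E)/Z_s(E)\bigr)\ge f(s)$ for all such $s$ and $E$, then
$\log m_s(F)-\int^sf$ is non-decreasing.
\end{enumerate}
The same holds with all inequalities reversed.
\end{lemma}

\begin{proof}
Fix $s$ and apply Lemma \ref{lem:local} to the $\sigma_s$-HN factors of $F$. For
$s'$ near $s$, the number $\pi\phi^\pm_{s'}(F)$ is an argument of $Z_{s'}(E)$, where
$E$ is $\sigma_s$-semistable of phase $\phi^\pm_s(F)$ and its class lies in a fixed
finite set. Similarly $m_{s'}(F)=\sum_j|Z_{s'}(E_j)|$, where the $E_j$ are
$\sigma_s$-semistable, their classes form one of finitely many lists, and
$\sum_j|Z_s(E_j)|=m_s(F)$. So all Dini derivatives of the continuous functions in
the statement are non-negative.
\end{proof}

\subsection{Leaving the real line}

Let $U,V\in\Hom(K_0(\cD),\C)$ and put $Z_w=U+wV$. Call an object $E$ \emph{good} if
$Z_w(E)\neq0$ for all $w\in\LL$. Suppose that $w\in\LL$ and $Z_w(E)\ne0$, and put
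$\mu=V(E)/Z_w(E)$. If $\mu\neq0$, the zero of $Z_\bullet(E)$ is $w-1/\mu$. Hence $E$
is good if and only if
\begin{equation}\label{eq:disc}
\Im\mu\ge|\Im w|\,|\mu|^2 .
\end{equation}
This inequality defines a closed disc, on which $\Im\mu\ge0$ and
$|\mu|\le1/|\Im w|$.

\begin{lemma}\label{lem:complexify}
Let $t\in\R$, and let $\sigma$ be a stability condition with central charge $Z_t$.
Assume that $V(E)/Z_t(E)\in\R$ for all $\sigma$-semistable $E$. Then for each
$w\in\LL$, the segment from $Z_t$ to $Z_w$ lifts to a path starting at $\sigma$.
Every object which is semistable at some point of this path is good.
\end{lemma}

\begin{proof}
Put $w(s)=t+s(w-t)$, and suppose that the segment lifts to a path $\sigma_s$ for
$0\le s\le s_1$. We first prove the last assertion, by a wall-crossing induction as
in \cite[Appendix A]{BMS16}. It holds at $s=0$ by hypothesis.

Let $E$ be $\sigma_s$-semistable and not good, so that $s>0$. Its number $\mu$ is a
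convex combination of the numbers $\mu$ of its stable factors. Since
\eqref{eq:disc} is a convex condition, some stable factor $E_1$ is not good.
Decrease $s$ until $E_1$ first ceases to be stable. This happens at some $s>0$,
because semistability is closed and $E_1$ is not $\sigma_0$-semistable. There $E_1$
is strictly semistable. Replace it by a stable factor $E_2$ which is not good, and
repeat.

By the support property on $[0,s_1]$, there are constants $c,C>0$ such that every
$\sigma_s$-semistable object satisfies $|Z_{w(s)}|\ge c$ and
$|\frac{d}{ds}Z_{w(s)}|\le C|Z_{w(s)}|$. So $e^{Cs}|Z_{w(s)}(E_j)|$ does not increase
while $s$ decreases, and it drops by at least $c$ at each replacement. The process
cannot continue forever, which is a contradiction.

Now suppose that the segment lifts on $[0,s_0)$. By \eqref{eq:disc} and Lemma
\ref{lem:variation}, the ratios $m_s(E)/m_{s_0/2}(E)$ are bounded below, uniformly in
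$E$ and in $s\in[s_0/2,s_0)$. These $\sigma_s$ therefore have a common support
constant. By Theorem \ref{thm:deform}, the lift extends to a neighbourhood of $s_0$.
\end{proof}

\subsection{Inducing slicings}

We need a version of \cite[Theorem 2.1.2]{Pol07} (see also \cite{MMS09}) in which
the left adjoint need not preserve coherence. The proof is Polishchuk's.

\begin{lemma}\label{lem:induce}
Let $\Phi\colon\cT\to\cT'$ be a conservative exact functor between triangulated
categories with coproducts. Assume that $\Phi$ preserves coproducts and has a left
adjoint $L$. Let $\cD'\subset\cT'$ be an essentially small triangulated subcategory
of compact objects, with a slicing $\cP$. Let $\cU'_\phi$ be the closure of
$\cP(>\phi)$ under coproducts and extensions, and assume that
\begin{equation}\label{eq:monad}
\Phi L\bigl(\cP(>\phi)\bigr)\subset\cU'_\phi\qquad\text{for all }\phi\in\R.
\end{equation}
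Then the categories $\Phi^{-1}\cP(\phi)$ form a slicing of $\Phi^{-1}(\cD')$, and
$\Phi$ preserves HN filtrations.
\end{lemma}

\begin{proof}
Let $\cU_\phi$ be the closure of $L(\cP(>\phi))$ under coproducts and extensions. The
generators are compact, so $\cU_\phi$ and $\cU'_\phi$ are aisles of t-structures
\cite[Theorem A.1]{AJS03}. We have $\Phi(\cU_\phi)\subset\cU'_\phi$ by
\eqref{eq:monad}. By adjunction, $E\in\cU_\phi^\perp$ if and only if
$\Phi E\in\cU_\phi'^{\perp}$. Hence $\Phi$ commutes with the truncation functors.

If $\Phi E\in\cD'$, its truncations are the pieces of its HN filtration, which lie in
$\cD'$. Truncating $E$ at successive values of $\phi$ therefore lifts the HN
filtration of $\Phi E$. Since $\Phi$ is conservative, $\Phi E\in\cP(>\phi)$ implies
$E\in\cU_\phi$. Together with the description of $\cU_\phi^\perp$, this gives the
required vanishing of morphisms.
\end{proof}

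We call the resulting slicing \emph{induced} by $\Phi$.

\section{Stability conditions on products of projective lines}\label{sec:lines}

Let $Y=(\PP^1)^M$ over an algebraically closed field. For $z\in\C^M$ put
$Z^Y_z(E)=\chi(E\otimes\cO(z))$. This is an affine function of each coordinate $z_a$.
For $\nu\in\Z^M$, the tilting bundle
$\bigoplus_{\epsilon\in\{0,1\}^M}\cO(-\nu-\epsilon)$ defines a heart of finite length,
\[
\cH_\nu=\{E\in D^b(Y):H^j(E\otimes\cO(\nu+\epsilon))=0\text{ for all }j\neq0
\text{ and }\epsilon\in\{0,1\}^M\}.
\]
If $t\in(\R\setminus\Z)^M$ has integer part $\lfloor t\rfloor=\nu$, then $Z^Y_t$ is a
positive combination of the $Z^Y_{\nu+\epsilon}$. So it is positive on the non-zero
objects of $\cH_\nu$. Put $\Omega=\LL\cup(\R\setminus\Z)$.

\subsection{Construction}

\begin{theorem}\label{thm:lines}
There is a continuous family $\sigma^Y_z\in\Stab(Y)$, $z\in\Omega^M$, with central
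charges $Z^Y_z$ and the following properties.
\begin{enumerate}
\item For real $t$, the heart of $\sigma^Y_t$ is $\cP(0)=\cH_{\lfloor t\rfloor}$.
\item Let $E$ be $\sigma^Y_z$-semistable and let $z_a\in\LL$. Then $Z^Y_\bullet(E)$, as
a function of the $a$-th coordinate alone, has no zero in $\LL$.
\item We have $\phi^\pm_z(E\otimes\cO(\nu))=\phi^\pm_{z+\nu}(E)$ for $\nu\in\Z^M$. The
family is equivariant under permutations of the factors.
\end{enumerate}
\end{theorem}

\begin{proof}
Property (iii) follows from (i) by uniqueness of lifts, since $\Omega^M$ is connected.
We prove the rest by induction on $M$.

Let $M=1$ and $z\in\LL$. Declare torsion sheaves to be semistable of phase $0$, and
$\cO(j)$ to be semistable of phase $\frac1\pi\arg(z+j+1)\in(-1,0)$. This is slope
stability. As $z$ tends to $t\in\R\setminus\Z$, the phases and the logarithms of the
masses converge uniformly. The phase of $\cO(j)$ tends to $0$ if
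$j\ge-\lfloor t\rfloor-1$, and to $-1$ otherwise. This gives (i), and (ii) is clear.

Let $M\ge2$. Fix an index $a$ and an integer $n$. Let $q\colon Y\to Y'$ forget the
$a$-th factor, and write $E(j)$ for the twist by $\cO(j)$ on that factor. Consider
\[
\Phi(E)=(E_0,E_1)=\bigl(q_*E(n),\,q_*E(n+1)\bigr),
\]
as a functor between unbounded derived categories of quasi-coherent sheaves. The
triangle $q^*E_0(-1)\to q^*E_1\to E(n+1)$ shows that $\Phi$ is conservative and
detects $D^b(Y)$. Its left adjoint satisfies
$\Phi L(F_0,F_1)=(F_0,F_0^{\oplus2}\oplus F_1)$. By Lemma \ref{lem:induce}, each
$\sigma^{Y'}_{z'}$ induces a slicing of $D^b(Y)$, in which $E$ is semistable of phase
$\phi$ if and only if $E_0,E_1\in\cP_{z'}(\phi)$. For $t\in(n,n+1)$, this slicing is
compatible with
\[
Z^Y_{(z',t)}(E)=(n+1-t)Z^{Y'}_{z'}(E_0)+(t-n)Z^{Y'}_{z'}(E_1).
\]
The support property holds because $K_0(Y)\cong K_0(Y')^{\oplus2}$. We obtain stability
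conditions that depend continuously on $(z',t)$ and satisfy (i).

For semistable $E$, the two summands above lie on one ray. So Lemma
\ref{lem:complexify} applies in the variable $z_a$. Lifting the segments that start at
$z_a=n+\frac12$ gives a continuous family $\sigma^{a,n}$ on
\[
\Omega_{a,n}=\{z\in\Omega^M:z_a\in\LL\cup(n,n+1)\},
\]
which satisfies (ii) for the index $a$.

If $a\neq b$, then $\Omega_{a,n}\cap\Omega_{b,l}$ is connected and contains real points.
So $\sigma^{a,n}=\sigma^{b,l}$ there. For fixed $b\neq a$ the sets $\Omega_{b,l}$ cover
$\Omega^M$, and hence $\sigma^{a,n}$ and $\sigma^{a,n'}$ also agree where both are
defined. The families glue, and the result satisfies (ii) for every index.
\end{proof}

\subsection{Estimates for phases and masses}

\begin{corollary}\label{cor:estimates}
Let $z,z'\in\LL^M$, let $t\in(\R\setminus\Z)^M$ and let $0\neq E\in D^b(Y)$.
\begin{enumerate}
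\item Both $\pi|\phi^\pm_z(E)-\phi^\pm_{z'}(E)|$ and $|\log m_z(E)-\log m_{z'}(E)|$ are at
most $\sum_ad_\LL(z_a,z'_a)$.
\item If $z'-z\in\R_{\ge0}^M$, then $\phi^\pm_{z'}(E)\ge\phi^\pm_z(E)$.
\item If $\Re z=t$, then $m_z(E)\ge m_t(E)$.
\item Put $\theta_a=\frac1\pi\arg(z_a-t_a)\in(-1,0)$. Then
\[
\sum_a\theta_a\;\le\;\phi^\pm_z(E)-\phi^\pm_t(E)\;\le\;\sum_a(\theta_a+1).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For an object that is semistable at $w\in\LL^M$, put $\mu_a=\partial_aZ^Y_w/Z^Y_w$. By
Theorem \ref{thm:lines}(ii) and \eqref{eq:disc}, we have $|\mu_a|\le1/|\Im w_a|$ and
$\Im\mu_a\ge0$. Now (i), (ii) and (iii) follow from Lemma \ref{lem:variation}, applied
along geodesics, horizontal segments and vertical segments respectively.

For (iv), use the path
\[
w_a(s)=t_a+\frac{1}{s+(z_a-t_a)^{-1}},\qquad s\in\R .
\]
It passes through $z$ at $s=0$ and tends to $t$ as $s\to\pm\infty$. We have
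$\dot w_a=-(w_a-t_a)^2$. For a semistable object it follows that
\[
\frac{d}{ds}\log\frac{Z^Y_w}{\prod_a(w_a-t_a)}
=\sum_a\bigl((w_a-t_a)-\mu_a(w_a-t_a)^2\bigr).
\]
Each summand has non-positive imaginary part. This is clear if $\mu_a=0$. Otherwise
$\mu_a=1/(w_a-r_a)$ with $\Im r_a\ge0$. The summand then vanishes if $r_a=t_a$, and in
all other cases it equals
\[
\Bigl(\frac1{w_a-t_a}+\frac1{t_a-r_a}\Bigr)^{-1},
\]
the inverse of a point of the upper half-plane. By Lemma \ref{lem:variation}, the
function $\phi^\pm_{w(s)}(E)-\frac1\pi\sum_a\arg(w_a(s)-t_a)$ is non-increasing. Its
limits at $-\infty$ and $+\infty$ are $\phi^\pm_t(E)+M$ and $\phi^\pm_t(E)$. Evaluating
at $s=0$ gives (iv).
\end{proof}

\section{Slodowy varieties in positive characteristic}

\subsection{Recap: exotic t-structures}

Let $G$ be the split simply connected group with Lie algebra $\fg$. Write $\ell$ for its
rank, $\omega_i$ for the fundamental weights, $\rho=\sum_i\omega_i$ and $N=\dim\cB$. We
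identify $\fh$ with $\C^\ell$ using the $\omega_i$. The line bundle $\cO(\nu)$ is globally
generated for dominant $\nu$.

After conjugation, $e$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ defined over $\Q$.
The slice is the affine subspace $S=e+\ker(\operatorname{ad}f)$. By transversality,
$X=T^*\cB\times_\fg S$ is smooth and is cut out of $T^*\cB$ by a regular sequence of
functions. We spread all of this out over a ring $R=\Z[1/n]$. For large primes $p$, put
$\Bbbk_p=\overline{\mathbb F}_p$ and let $\cD_p$ be the analogue of $\cD$ over $\Bbbk_p$.
Our varieties are defined over $\mathbb F_p$, so we identify them with their Frobenius
twists.

Let $A_0$ be the fundamental alcove, and write $b\mapsto\bar b$ for the projection
$\BB\to\Waff$. The space $\Treg$ is contractible, because translation by $-i\rho$ pushes
it into the convex set $\TT$. Fix a lift of $\Treg$ to $\widetilde{\hreg}$. For an alcove
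$A$, let $b_A\in\BB$ be the deck transformation that carries the lift of $A_0$ to the lift
of $A$. The elements $b_A$ generate $\BB$, and the $\bar b_A$ exhaust $\Waff$.

Let $\Diff$ be the sheaf of crystalline differential operators on $\cB_{\Bbbk_p}$. Its order
filtration has associated graded $\Sym T_\cB$, and its centre is the sheaf of functions on
the Frobenius twist of $T^*\cB$. The following theorem collects all the representation
theory that we use.

\begin{theorem}[\cite{BMR08,BR12,BM13,ABM15}]\label{thm:exotic}
After enlarging $n$, the following hold.
\begin{enumerate}
\item For each alcove $A$ there is a tilting object $\cE_A$ on $X_R$. Its endomorphism
algebra is finite over $\cO(S)$ and commutes with base change. Over $\C$ and over
$\Bbbk_p$, the functor $\mathrm{R}\Hom(\cE_A,-)$ defines a bounded t-structure on $\cD$,
respectively $\cD_p$. Its heart $\cA_A$ is the category of finite-dimensional modules over
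this algebra that are supported at $e$.
\item Over $\C$, we have $Z_x(F)>0$ for $x\in A$ and $0\neq F\in\cA_A$. The heart $\cA_A$
is preserved by the centraliser of $(e,h,f)$.
\item The group $\BB$ acts on $\cD$ by autoequivalences, up to isomorphism. We have
$Z_{\bar b\lambda}(bF)=Z_\lambda(F)$ and $\cA_A=b_A\cA_{A_0}$.
\item Over $\Bbbk_p$, there is a support-preserving equivalence between coherent sheaves on
$T^*\cB$ supported on $\cB_e$ and coherent $\Diff$-modules supported on $\cB_e$, and likewise
for complexes with such cohomology. Let
\[
\Theta_p\colon\cD_p\longrightarrow D^b(\cB_{\Bbbk_p})
\]
be the pushforward to $T^*\cB$, followed by this equivalence and by the functor that forgets
the connection. For every weight $\nu$,
\begin{equation}\label{eq:dim}
\chi(\Theta_pF\otimes\cO(\nu))=p^N\,Z_{(\nu+\rho)/p}(F).
\end{equation}
If $(\nu+\rho)/p\in A$ and $F\in\cA_A$, then $H^j(\Theta_pF\otimes\cO(\nu))=0$ for $j\neq0$.
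\end{enumerate}
\end{theorem}

The tilting objects and their t-structures are constructed in
\cite[\S\S1.5, 1.8]{BM13}; see \cite[\S5]{BM13} for the centraliser. The braid action is
constructed in \cite{BR12}. The positivity and equivariance of $Z_\lambda$ are in
\cite{ABM15}. The equivalence and formula \eqref{eq:dim} are in \cite[\S\S5, 6.2]{BMR08},
and the comparison of t-structures is in \cite[\S\S1.6, 1.8]{BM13}. Signs vary between these
sources. We index the hearts so that (iv) holds, and we identify $\BB$ with the abstract
braid group so that (iii) holds.

\subsection{From projective lines to $D$-modules}

Let $j\colon\cB\hookrightarrow P=\prod_i\PP^{n_i}$ be the embedding given by the line bundles
$\cO(\omega_i)$. Put $M=\sum_in_i$, and let
\[
\varpi\colon Y=(\PP^1)^M\longrightarrow P
\]
be the product of the symmetrisation maps $(\PP^1)^{n_i}\to\PP^{n_i}$. It is finite and flat
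of degree $r=\prod_in_i!$. For $\zeta\in\C^\ell$, let $\hat\zeta\in\C^M$ be obtained by
repeating each $\zeta_i$ exactly $n_i$ times. Then $\varpi^*\cO(\nu)=\cO(\hat\nu)$. We
consider the conservative functor
\[
\Psi_p=\varpi^*j_*\Theta_p\colon\cD_p\longrightarrow D^b(Y_{\Bbbk_p}).
\]

\begin{proposition}\label{prop:modp}
There is a constant $c>0$, independent of $p$, with the following property. If $p\gg0$ and
$\Im\zeta_i\le-c$ for all $i$, then $\Psi_p$ induces a slicing of $\cD_p$ from
$\sigma^Y_{\hat\zeta}$.
\end{proposition}

\begin{proof}
Over $\Q$, a multigraded free resolution gives an exact sequence
\begin{equation}\label{eq:res}
0\to V_m\to\dots\to V_1\to\cO_P\to j_*\cO_\cB\to0,
\end{equation}
where each $V_k$ is a sum of line bundles. It remains exact modulo large primes. Let $\Xi$ be
the finite set consisting of the degrees of these line bundles and of all sums of distinct
roots, including $0$. Choose $c$ so that $\sum_in_i|\nu_i|<\pi c$ for all $\nu\in\Xi$. By
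Theorem \ref{thm:lines}(iii) and Corollary \ref{cor:estimates}(i),
\begin{equation}\label{eq:small}
|\phi^\pm(E\otimes\cO(\nu))-\phi^\pm(E)|<1\qquad(\nu\in\Xi)
\end{equation}
holds on $Y$, where we write $\cO(\nu)$ for $\cO(\hat\nu)$. By the projection formula, it will
also hold for the slicings induced on $P$ and on $\cB$.

We apply Lemma \ref{lem:induce} four times, to unbounded derived categories of quasi-coherent
modules. Each functor below is conservative and preserves coproducts, so the condition to check
is \eqref{eq:monad}. The first two steps follow Li \cite{Li26}.

\smallskip\noindent\emph{Step 1: the functor $\varpi^*$.}
We claim that the structure sheaf of $Y\times_PY$ has a filtration whose factors are line
bundles of non-positive multidegree on graphs of permutations in $\prod_iS_{n_i}$. It is enough
to treat $P=\PP^n$.

For $k\le n$, let $\Gamma_k$ be the scheme of points $(x_1,\dots,x_k;y_1,\dots,y_n)$ such that
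$x_1+\dots+x_k\le y_1+\dots+y_n$ as divisors on $\PP^1$. Then $\Gamma_n=Y\times_PY$. Each map
$\Gamma_k\to\Gamma_{k-1}$ is the residual divisor, and so is finite and flat. The scheme
$\Gamma_1\subset\PP^1\times Y$ is the sum of the Cartier divisors $D_a=\{x_1=y_a\}\cong Y$. Hence
$\cO_{\Gamma_1}$ has a filtration with factors $\cO_{D_a}(-\sum_{b<a}D_b)$, which have
non-positive multidegree. Pull this filtration back to $\Gamma_n$. The preimage of $D_a$ is the
product of $\PP^1$ with the analogous scheme for the other $n-1$ points $y_b$. The claim follows
by induction on $n$.

Therefore $\varpi^*\varpi_*E$ is an iterated extension of objects $g^*E\otimes\cO(-\nu)$, with
$g\in\prod_iS_{n_i}$ and $\nu\in\Z^M_{\ge0}$. These permutations fix $\hat\zeta$. By Theorem
\ref{thm:lines}(iii) and Corollary \ref{cor:estimates}(ii), the functor $\varpi^*\varpi_*$
preserves $\cP(\le\phi)$. The left adjoint of $\varpi^*$ is
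$L=\varpi_*(\omega_{Y/P}\otimes-)$. So $\varpi^*L$ is left adjoint to $\varpi^*\varpi_*$ on
$D^b(Y)$, and it preserves $\cP(>\phi)$. We obtain a slicing of $D^b(P)$.

\smallskip\noindent\emph{Step 2: the functor $j_*$.}
By \eqref{eq:res}, the object $j_*j^*E$ is an iterated extension of $E$ and of objects
$E\otimes\cO(\nu)[k]$ with $\nu\in\Xi$ and $k\ge1$. So \eqref{eq:monad} follows from
\eqref{eq:small}. We obtain a slicing of $D^b(\cB)$.

\smallskip\noindent\emph{Step 3: forgetting the connection.}
The left adjoint is $\Diff\otimes_\cO-$. Let $E\in\cP(>\phi)$ on $\cB$. The complex
$\Diff\otimes_\cO E$ is the homotopy colimit of the complexes $\Diff_{\le m}\otimes_\cO E$, and
these are iterated extensions of the objects $\Sym^kT_\cB\otimes E$. The category $\cU'_\phi$ is
closed under homotopy colimits. So it suffices to show that
$\Sym^kT_\cB\otimes E\in\cP(>\phi)$ for every $k$.

Let $\fb\subset\fg\otimes\cO_\cB$ be the tautological bundle of Borel subalgebras, so that
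$T_\cB=(\fg\otimes\cO_\cB)/\fb$. In any characteristic we have the Koszul resolution
\[
\cdots\to\Sym^{k-2}\fg\otimes\textstyle\bigwedge^2\fb\to\Sym^{k-1}\fg\otimes\fb\to
\Sym^k\fg\otimes\cO_\cB\to\Sym^kT_\cB\to0 .
\]
Each $\bigwedge^l\fb$ is filtered by line bundles $\cO(\nu)$ with $\nu\in\Xi$. Thus
$\Sym^kT_\cB\otimes E$ is an iterated extension of copies of $E$ and of objects
$E\otimes\cO(\nu)[l]$ with $\nu\in\Xi$ and $l\ge1$. By \eqref{eq:small}, it lies in $\cP(>\phi)$.

We obtain a slicing on bounded complexes of $\Diff$-modules with $\cO_\cB$-coherent cohomology.
The support of such a complex in $T^*\cB$ is finite over $\cB$. It is therefore proper, and it has
finite image in $\fg$. So this category is an orthogonal direct sum of blocks indexed by points of
$\fg$. A slicing restricts to each block, by uniqueness of HN filtrations. By Theorem
\ref{thm:exotic}(iv), the block of $e$ is $D^b\Coh_{\cB_e}(T^*\cB)$.

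\smallskip\noindent\emph{Step 4: the pushforward from $X$ to $T^*\cB$.}
Here $\Phi L$ is the tensor product with the Koszul complex of a sequence of functions. So
$\Phi L(E)$ is an iterated extension of objects $E[k]$ with $k\ge0$, and \eqref{eq:monad} holds.
\end{proof}

\subsection{Comparison with the exotic hearts}

For $\lambda\in\fh$ and $F\in\cD_p$, put
\[
Z^p_\lambda(F)=r^{-1}p^{-N}Z^Y_{p\hat\lambda}(\Psi_pF).
\]
For $\lambda\in\TT$ and $F\neq0$, put also
\[
\phi^\pm_{p,\lambda}(F)=\phi^\pm_{p\hat\lambda}(\Psi_pF),\qquad
m_{p,\lambda}(F)=r^{-1}p^{-N}m_{p\hat\lambda}(\Psi_pF).
\]
Fix $\lambda\in\TT$. Once $p$ is large, Proposition \ref{prop:modp} applies to $\zeta=p\lambda$.
These quantities are then the central charge, the phases and the mass for a slicing of $\cD_p$.
We write $H_A^k$ for cohomology with respect to $\cA_A$, and $|y|=\max_iy_i$.

\begin{lemma}\label{lem:compare}
\begin{enumerate}
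\item There are weights $\nu_1,\dots,\nu_r$, bounded independently of $p$, such that
$Z^p_\lambda=\frac1r\sum_kZ_{\lambda+(\nu_k+\rho)/p}$.
\item Let $x\in A$ have irrational coordinates, and let $\delta>0$ be a rational number with
$x\pm\delta\rho\in A$. For $p\gg0$ and all $\lambda=x-iy\in\TT$, we have
\begin{align}
m_{p,\lambda}(F)&\ge\sum_kZ^p_x(H^k_AF)&&\text{for }0\neq F\in\cD_p,\label{eq:lower}\\
|\phi^\pm_{p,\lambda}(F)|&\le\frac{M|y|}{\pi\delta}&&\text{for }0\neq F\in\cA_A.\label{eq:narrow}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
First let $P=\PP^n$ and $\epsilon\in\{0,1\}^n$. By the K\"unneth formula, no twist of the vector
bundle $\varpi_*\cO(\epsilon)$ has cohomology in degrees strictly between $0$ and $n$. By Horrocks'
criterion it is a sum of line bundles, and looking at $H^0$ and $H^n$ shows that their degrees lie
in $[1-n,1]$. Taking exterior products, we find in general that $\varpi_*\cO(\epsilon)$ is a sum of
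$r$ line bundles $\cO(\nu)$, with $\nu$ bounded independently of $p$. For $\epsilon=0$, the
projection formula and \eqref{eq:dim} give (i) when $p\lambda$ is integral. Both sides are
polynomials, so (i) holds for all $\lambda$.

Let $x'$ be one of $x$, $x-\delta\rho$, $x+\delta\rho$, and put $\kappa=\lfloor px'\rfloor$. The
cohomology of $\Psi_pF\otimes\cO(\hat\kappa+\epsilon)$ is a sum of the cohomologies of complexes
$\Theta_pF\otimes\cO(\kappa+\nu)$, with $\nu$ bounded. For $p\gg0$ we have
$(\kappa+\nu+\rho)/p\in A$. By Theorem \ref{thm:exotic}(iv), the functor $\Psi_p$ sends $\cA_A$ into
$\cH_{\hat\kappa}$, which is the heart of $\sigma^Y_{p\hat x'}$.

For $x'=x$, this shows that the mass of $\Psi_pF$ at $p\hat x$ is $rp^N\sum_kZ^p_x(H^k_AF)$. So
\eqref{eq:lower} follows from Corollary \ref{cor:estimates}(iii). For \eqref{eq:narrow}, use
Corollary \ref{cor:estimates}(iv) with $t=p\hat x'$. For $x'=x-\delta\rho$ we have
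$\theta_a\ge-|y|/\pi\delta$, which gives the lower bound. For $x'=x+\delta\rho$ we have
$\theta_a+1\le|y|/\pi\delta$, which gives the upper bound.
\end{proof}

\section{The covering in characteristic zero}

\subsection{Reduction modulo large primes}

Fix a non-principal ultrafilter on the set of primes. From now on, ``almost all $p$'' and $\lim_p$
refer to this ultrafilter. The ultraproduct $K$ of the fields $\Bbbk_p$ is algebraically closed, of
characteristic zero, and has the cardinality of the continuum. We fix an isomorphism $K\cong\C$ of
ground fields.

Let $\cD^*$ be the ultraproduct of the categories $\cD_p$. Its objects are sequences $(F_p)$, and its
morphism spaces are the ultraproducts of the morphism spaces. It is triangulated: a triangle is exact
if it is exact for almost all $p$.

For a non-zero object $F$ of $\cD$ or $\cD_p$, let $\len(F)$ be the total length of its cohomology
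with respect to $\cA_{A_0}$. Let $\psi^+(F)$ and $\psi^-(F)$ be the largest and smallest $k$ with
$H^{-k}_{A_0}F\neq0$.

\begin{lemma}\label{lem:reduction}
There is a fully faithful exact functor $\cD\to\cD^*$, $F\mapsto(F_p)$, with the following properties.
\begin{enumerate}
\item For each $F$ and each alcove $A$, we have $Z_\bullet(F_p)=Z_\bullet(F)$ and
$H^k_A(F_p)\cong(H^k_AF)_p$ for almost all $p$.
\item For each $A$ and almost all $p$, reduction is a bijection between the simple objects of the
hearts $\cA_A$ in $\cD$ and in $\cD_p$.
\item Every sequence on which $\len$ and $\psi^\pm$ are bounded lies in the essential image.
\end{enumerate}
\end{lemma}

\begin{proof}
An object $F\in\cD$ comes from a perfect complex on $X_{R'}$ supported on $\cB_e$, for some finitely
generated $R$-subalgebra $R'\subset K$. The same holds for any finite diagram. The inclusion
$R'\subset K$ is the ultraproduct of homomorphisms $R'\to\Bbbk_p$, defined for almost all $p$. Let
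$F_p$ be the base change of $F$. This defines an exact functor.

Since $\cB_e$ is proper, $\mathrm R\Hom(F,F')$ is a perfect complex over $R'$ that commutes with base
change. After localising $R'$, its cohomology modules are free. This proves that the functor is fully
faithful. The same argument, applied to $\mathrm R\Hom(\cE_A,F)$ and to
$\mathrm R\Gamma(F\otimes\cO(\nu))$, proves (i).

The simple objects of $\cA_A$ are the simple modules of the fibre of $\End(\cE_A)^{\mathrm{op}}$ at
$e$. This is a finite-dimensional algebra. Over $K$ it surjects onto the product of the matrix algebras
of its simple modules, with nilpotent kernel. Both properties persist for almost all $p$, which proves
(ii).

The essential image is a triangulated subcategory. A sequence as in (iii) is built, by a bounded number
of extensions, from simple objects placed in a bounded range of degrees. There are finitely many
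possible lists of such objects, so one list occurs for almost all $p$. Now (iii) follows from (ii).
\end{proof}

\subsection{The tube domain}

The heart $\cA_{A_0}$ has finite length and finitely many simple objects. So $K_0(\cD)$ is free of
finite rank.

\begin{theorem}\label{thm:tube}
There is a continuous family $\sigma_\lambda\in\Stab(\cD)$, $\lambda\in\TT$, with central charges
$Z_\lambda$, such that
\begin{equation}\label{eq:limits}
\phi^\pm_\lambda(F)=\lim_p\phi^\pm_{p,\lambda}(F_p),\qquad m_\lambda(F)=\lim_pm_{p,\lambda}(F_p).
\end{equation}
It has the following properties.
\begin{enumerate}
\item $d(\sigma_\lambda,\sigma_{\lambda'})\le\sum_in_i\,d_\LL(\lambda_i,\lambda'_i)$.
\item The functions $\phi^\pm_\lambda(F)$ are non-decreasing in each $\Re\lambda_i$.
\item If $x=\Re\lambda$ lies in an alcove $A$, then $m_\lambda(F)\ge\sum_kZ_x(H^k_AF)$.
\item If $0\neq F\in\cA_A$ and $\lambda$ tends to a point of $A$, then $\phi^\pm_\lambda(F)\to0$.
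\end{enumerate}
\end{theorem}

\begin{proof}
We first show that for each $\lambda\in\TT$ there is a constant $C$ such that, for almost all $p$ and
\emph{all} non-zero $F\in\cD_p$,
\begin{equation}\label{eq:uniform}
C^{-1}\len(F)\le m_{p,\lambda}(F)\le C\len(F),\qquad|\phi^\pm_{p,\lambda}(F)-\psi^\pm(F)|\le C.
\end{equation}
The distance $d_\LL$ is invariant under multiplication by $p$. By Corollary \ref{cor:estimates}(i), it
is therefore enough to prove \eqref{eq:uniform} for one value of $\lambda$.

Choose $\lambda=x-iy$ as in Lemma \ref{lem:compare}(ii), with $A=A_0$ and $M|y|/\pi\delta\le1/4$. By
Lemmas \ref{lem:compare}(i) and \ref{lem:reduction}, the values of $Z^p_x$ on the simple objects
converge to the values of $Z_x$, which are positive. So \eqref{eq:lower} gives the lower bound on the
mass. By \eqref{eq:narrow}, the objects of $\cA_{A_0}$ have all their phases in $[-1/4,1/4]$. The HN
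filtration of $\Psi_pF$ therefore refines the image of the cohomology filtration of $F$. This gives the
bound on the phases, and also
\[
m_{p,\lambda}(F)\le\sqrt2\sum_k\Re Z^p_\lambda(H^k_{A_0}F)\le C\len(F).
\]

Now fix any $\lambda\in\TT$. Let $\cP_\lambda(\phi)$ consist of $0$ and of those $F\in\cD$ for which
\[
\lim_p\phi^+_{p,\lambda}(F_p)=\lim_p\phi^-_{p,\lambda}(F_p)=\phi .
\]
These categories are closed under extensions and are compatible with the shift. There are no non-zero
morphisms from a larger phase to a smaller one, because this holds in $\cD_p$ for almost all $p$ and
reduction is faithful.

Let $F\in\cD$ be non-zero. For almost all $p$, Proposition \ref{prop:modp} gives an HN filtration of
$F_p$. By \eqref{eq:uniform}, the lengths of its factors add up to at most $C^2\len(F)$, and the
invariants $\psi^\pm$ of the factors are bounded. In particular the number of factors is the same for
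almost all $p$. By Lemma \ref{lem:reduction}, these filtrations come from a filtration of $F$ in $\cD$.
Its factors lie in categories $\cP_\lambda(\phi_k)$ with $\phi_1\ge\phi_2\ge\cdots$. Merging the factors
of equal phase gives an HN filtration. So $\cP_\lambda$ is a slicing.

For non-zero $F\in\cP_\lambda(\phi)$, Lemma \ref{lem:compare}(i) gives
\[
Z_\lambda(F)=\lim_pZ^p_\lambda(F_p)=e^{i\pi\phi}\lim_pm_{p,\lambda}(F_p),
\]
and the last limit is at least $C^{-1}\len(F)$. Thus $(\cP_\lambda,Z_\lambda)$ is a stability condition
with the support property, and \eqref{eq:limits} holds.

Properties (i) and (ii) are the limits of Corollary \ref{cor:estimates}(i) and (ii), and (i) implies
continuity. When $\Re\lambda$ has irrational coordinates, \eqref{eq:lower} and \eqref{eq:narrow} pass to
the limit. They extend to all $\Re\lambda\in A$ by continuity, and this gives (iii) and (iv).
\end{proof}

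\subsection{The walls of the tube}

\begin{proposition}\label{prop:closed}
The family $\sigma_\lambda$ extends continuously to $\Treg$. For $x$ in an alcove $A$, the stability
condition $\sigma_x$ has $\cP(0)=\cA_A$.
\end{proposition}

\begin{proof}
Let $\lambda_0=x_0-iy_0\in\Treg$. For each root $\alpha$, either
$\langle y_0,\alpha^\vee\rangle\neq0$ or $\langle x_0,\alpha^\vee\rangle\notin\Z$. So for some small
$\delta>0$ the point $x_0+\delta y_0$ lies in an alcove $A$.

For $\lambda=x-iy\in\TT$ near $\lambda_0$, the point $x+\delta y$ stays in a compact subset of $A$.
Moreover $d_\LL(\lambda_i,\lambda_i+\delta y_i)\le\delta$, however small $y_i$ may be. By Theorem
\ref{thm:tube}(i) and (iii),
\[
m_\lambda(F)\ge e^{-M\delta}\,m_{\lambda+\delta y}(F)
\ge e^{-M\delta}\sum_kZ_{x+\delta y}(H^k_AF)\ge C^{-1}\|F\|,
\]
where $C$ does not depend on $\lambda$ or $F$.

Choose a ball $U$ about $\lambda_0$ on which this holds and on which
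$\|Z_\lambda-Z_{\lambda'}\|<1/C$. Pick a point of $U\cap\TT$. By Theorem \ref{thm:deform}, the central
charges over $U$ lift to a continuous family through the stability condition at that point. This lift
agrees with $\sigma_\lambda$ on the convex set $U\cap\TT$. This proves the first statement.

For $x\in A$, Theorem \ref{thm:tube}(iv) gives $\cA_A\subset\cP_x(0)\subset\cP_x(-\frac12,\frac12]$.
Nested hearts of bounded t-structures are equal, which proves the second statement.
\end{proof}

\subsection{The covering property}

Let $\cS$ be the space of pairs $(\lambda,\sigma)\in\hreg\times\Stab(\cD)$ such that $\sigma$ has central
charge $Z_\lambda$. By Theorem \ref{thm:deform}, the projection $\cS\to\hreg$ is a local homeomorphism.
For the resulting complex structure, the map $\cS\to\Stab(\cD)$ is holomorphic. By Theorem
\ref{thm:exotic}(iii), the group $\BB$ acts on $\cS$, covering the action of $\Waff$.

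Proposition \ref{prop:closed} gives a section $s\colon\Treg\to\cS$. It satisfies
\begin{equation}\label{eq:sheets}
s(\bar b_Ax)=b_A\,s(x)\qquad(x\in A_0),
\end{equation}
since both sides have the same central charge and the same heart. Put
$\cS^\circ=\bigcup_{b\in\BB}b\,s(\Treg)$.

\begin{theorem}\label{thm:main}
The space $\cS^\circ$ is a connected component of $\cS$, and $\cS^\circ\to\hreg$ is a covering map. The
section $s$ extends to a $\BB$-equivariant map $\widetilde{\hreg}\to\cS^\circ$, and hence gives a
$\BB$-equivariant holomorphic map $\iota\colon\widetilde{\hreg}\to\Stab(\cD)$.

If $\fg$ is simple and $e$ is not regular, then $\cS^\circ\to\Stab(\cD)$ is an embedding onto a complex
submanifold of dimension $\ell$.
\end{theorem}

\begin{proof}
Call a translate $b\,s$ a \emph{sheet}. It is a section over the closed tube $w\Treg$, where $w\in W$ is
the linear part of $\bar b$. We claim the following: if $(\lambda,\sigma)\in\cS^\circ$ and
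$\lambda\in w\Treg$, then some sheet over $w\Treg$ passes through $(\lambda,\sigma)$.

Suppose first that $\lambda$ is real, so that it lies in every closed tube. By \eqref{eq:sheets}, after
applying an element of $\BB$ we may assume that the point is $s(x)$ with $x\in A_0$. Every sheet
$b_A^{-1}s$ passes through $s(x)$, and every $w\in W$ is the linear part of some $\bar b_A^{-1}$. This
proves the claim for real points.

In general write $\lambda=x-iy$, and choose $\delta>0$ such that $x+\delta y\in\hreg$. Go horizontally
from $\lambda$ to $\lambda+\delta y$, and then vertically to the real point $x+\delta y$. This path lies
in $\hreg$, and in every closed tube that contains $\lambda$. Follow a sheet through $(\lambda,\sigma)$
along the path, and take a sheet over $w\Treg$ through the endpoint. By uniqueness of lifts, the second
sheet passes through $(\lambda,\sigma)$. This proves the claim.

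Given $\lambda\in\hreg$, choose a ball $U\subset\hreg$ about $\lambda$ that meets only those closed tubes
which contain $\lambda$. The intersections of $U$ with these tubes are convex and contain $\lambda$, and
so do their pairwise intersections. By the claim and uniqueness of lifts, the sheets through a point of
$\cS^\circ$ over $\lambda$ glue to a continuous section $U\to\cS^\circ$. Distinct sections of this kind
are disjoint and have open images. Every point of $\cS^\circ$ over $U$ lies on a sheet that is defined at
$\lambda$, and hence on one of these sections. So $\cS^\circ\to\hreg$ is a covering map, and $\cS^\circ$
is a union of components of $\cS$.

By \eqref{eq:sheets}, the connected set $s(\Treg)$ meets its translate by each $b_A$. These elements
generate $\BB$, so $\cS^\circ$ is connected. Let $\tilde s\colon\widetilde{\hreg}\to\cS^\circ$ be the map
of coverings that equals $s$ on the chosen lift of $\Treg$. By \eqref{eq:sheets}, the maps
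$\tilde s\circ b_A$ and $b_A\circ\tilde s$ agree on the lift of $A_0$. They therefore agree everywhere,
and $\tilde s$ is $\BB$-equivariant.

Finally, let $\fg$ be simple and $e$ non-regular. The non-regular nilpotent elements form the closure of
the subregular orbit, which is the Richardson orbit of every parabolic subgroup of semisimple rank one.
So for each $i$, the fibre $\cB_e$ contains a line $C_i$ of type $\alpha_i$. Since
$Z_\lambda(\cO_{C_i})=\lambda_i+1$, the map $\lambda\mapsto Z_\lambda$ is a closed embedding of $\fh$.
Hence $\cS\to\Stab(\cD)$ is an embedding.
\end{proof}

\section{Applications to geometric and equivariant stability conditions}

\subsection{Skyscraper sheaves}

\begin{proposition}\label{prop:points}
For $\lambda\in\TT$ and $o\in\cB_e$, the sheaf $\cO_o$ is $\sigma_\lambda$-stable of phase $0$.
\end{proposition}

\begin{proof}
The reductions of $\cO_o$ are skyscraper sheaves, and $\Psi_p$ sends them to sheaves of finite length on
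$Y$. Such a sheaf lies in every heart $\cH_\nu$. In Corollary \ref{cor:estimates}(iv), let all
coordinates of $t$ tend to $-\infty$, and then to $+\infty$. We find that the sheaf is
$\sigma^Y_z$-semistable of phase $0$ for every $z\in\LL^M$. By \eqref{eq:limits}, the sheaf $\cO_o$ is
$\sigma_\lambda$-semistable of phase $0$.

Let $F_1,\dots,F_m$ be its stable factors. They remain stable near $\lambda$. By Theorem
\ref{thm:tube}(ii), the holomorphic functions $\partial_iZ_\bullet(F_k)/Z_\bullet(F_k)$ have non-negative
imaginary part there. At $\lambda$ we have $Z_\lambda(F_k)>0$, and $\sum_k\partial_iZ_\lambda(F_k)=0$
because $Z_\bullet(\cO_o)=1$. So all these imaginary parts vanish at $\lambda$. By the open mapping
theorem, the functions are constant. Since $Z_\bullet(F_k)$ is a polynomial, it must itself be constant.
Thus the numbers $Z_\lambda(F_k)=\chi(F_k)$ are positive integers with sum $1$, and $m=1$.
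\end{proof}

\begin{example}
\begin{enumerate}
\item Let $\fg$ be simple and simply-laced, and let $e$ be subregular. Then $X$ is the minimal resolution
of a Kleinian singularity. Theorem \ref{thm:main} recovers the covering of \cite{Bri09}, on the slice
where points have central charge $1$.
\item Let $e=0$. Then $X=T^*\cB$ has dimension $2N$, and $\Stab(\cD)$ has dimension $|W|$. By Weyl's
dimension formula,
\[
Z_\lambda(\cO_\cB(\nu))=\prod_{\alpha>0}
\frac{\langle\lambda+\nu+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}.
\]
The zero sets of these polynomials sweep out exactly the affine root hyperplanes. Theorem
\ref{thm:main} says that the family continues along every path which avoids them.
\end{enumerate}
\end{example}

\subsection{Fusion-equivariance and Morita duality}

Let a fusion category $\cC$ act on $\cD$. Following \cite{DHL}, a central charge is
\emph{$\cC$-equivariant} if $Z(C\otimes F)=\operatorname{FPdim}(C)Z(F)$ for all $C\in\cC$ and $F\in\cD$. A
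stability condition is $\cC$-equivariant if its central charge is, and if $\cC$ preserves every
$\cP(\phi)$.

\begin{corollary}\label{cor:fusion}
\begin{enumerate}
\item Suppose that $\cC$ preserves some heart $\cA_A$ and that every $Z_\lambda$ is $\cC$-equivariant.
Then $\iota$ takes values in $\Stab_\cC(\cD)$.
\item Let $H\subset G$ be a finite subgroup centralising $(e,h,f)$. The forgetful functor $\cD^H\to\cD$
induces from $\iota$ a holomorphic map $\widetilde{\hreg}\to\Stab_{\rep(H)}(\cD^H)$. Here, as in
\cite[Appendix A]{DHL}, the support property on $\cD^H$ refers to the lattice $K_0(\cD)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Theorem A and Appendix A]{DHL}, the subset $\Stab_\cC(\cD)$ is closed, and it is open in the set
of stability conditions with $\cC$-equivariant central charge. Its preimage in the connected space
$\cS^\circ$ is therefore open and closed. This preimage contains $s(x)$ for $x\in A$, which proves (i).

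The group $H$ preserves $\cA_A$ by Theorem \ref{thm:exotic}(ii). It preserves $Z_\lambda$ because the line
bundles $\cO(\nu)$ are $G$-equivariant. So (i) applies to $\cC=\mathsf{vec}_H$. The action of $H$ extends
to quasi-coherent sheaves supported on $\cB_e$. Hence \cite[Theorem B]{DHL} applies, and says that the
forgetful functor induces a biholomorphism
$\Stab_{\mathsf{vec}_H}(\cD)\to\Stab_{\rep(H)}(\cD^H)$. This proves (ii).
\end{proof}

\end{document}
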